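\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\ka{\kappa}
\newcommand\la{\lambda}
\newcommand\eps{\varepsilon}
\newcommand\Ga{\Gamma}
\newcommand\M{\mathcal{M}}
\newcommand\Y{\mathcal{Y}}
\newcommand\PP{\mathcal{P}}
\newcommand\hH{\widehat H}
\newcommand\hI{\widehat I}
\newcommand\exc{\mathrm{exc}}
\newcommand\op{o_{\mathrm p}}
\newcommand\dH{d_{\mathrm H}}

\begin{document}
\title{Sparse random graphs: convergence in the partition metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bollob\'as and Riordan proved that the set of edge densities arising from
partitions of the sparse random graph $G(n,\ka)$ is concentrated, about a set
that might depend on $n$. They conjectured that it converges. We prove this
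conjecture, and obtain convergence in probability for unbounded kernels as well.

The same method shows that $G(n,\ka)$ and random regular graphs converge in the
coloured neighbourhood metric, i.e., locally--globally, and that every finite
spin system with positive weights on $G(n,\ka)$ has a limiting free energy. No
convexity is assumed; in particular, the normalized minimum bisection converges.
\end{abstract}

\section{Introduction}

Dense graphs have an essentially unique limit theory~\cite{BCLSV}, and random
graphs are its first examples of convergent sequences. For graphs with
$\Theta(n)$ edges, Bollob\'as and Riordan~\cite{BR} examined several competing
metrics, testing each against the random graphs of Bollob\'as, Janson and
Riordan~\cite{BJR}. In the cut metric no non-trivial sequence converges. In the
local metrics random graphs do converge, and the kernels with a given limit were
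classified in~\cite{BR} in the finite-type case, and by Hladk\'y, Hng and
Limbach~\cite{HHL} when the expected degrees are bounded. However, local metrics
cannot tell $G(n,c/n)$ from a random bipartite graph. For the global metrics
designed to do so, convergence was left open. Our aim is to prove it.

A \emph{kernel} is a symmetric integrable function $\ka:[0,1]^2\to[0,\infty)$.
To form $G(n,\ka)$, choose $x_1,\dots,x_n$ independently and uniformly from
$[0,1]$, and join $i$ to $j$ with probability $\min\{\ka(x_i,x_j)/n,1\}$,
independently for different pairs. For an $n$-vertex graph $G$, let $\M_k(G)$ be
the set of matrices
\[
 \bigl(n\,e(P_i,P_j)/(|P_i||P_j|)\bigr)_{i,j\le k},
\]
where $(P_1,\dots,P_k)$ runs over the partitions of $V(G)$ into parts whose sizes
differ by at most one. Convergence in the \emph{partition metric} means
convergence of each $\M_k(G)$ in the Hausdorff distance $\dH$.

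Theorem~5.4 of~\cite{BR} states that, for bounded $\ka$, there are non-random sets
$Y_n$ with $\dH(\M_k(G(n,\ka)),Y_n)\to0$ in probability. Our main result removes the
dependence on $n$, and so proves Conjecture~5.3 of that paper.

\begin{theorem}\label{main}
For every kernel $\ka$ and every $k\ge2$ there is a compact set $Y$ such that
$\dH(\M_k(G(n,\ka)),Y)\to0$ in probability. If $\ka$ is bounded, then the
convergence holds with probability~$1$, however the graphs are coupled.
\end{theorem}

In particular, the minimum size of a bisection of $G(n,c/n)$, divided by $n$,
converges to a constant.

A finer metric was also introduced in~\cite{BR}. Each $k$-colouring of $G$ gives a
probability distribution, that of the coloured ball of radius $h$ about a random
vertex. Convergence in the \emph{coloured neighbourhood metric} means that, for
all $k$ and $h$, the set of these distributions converges in the Hausdorff
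distance associated to total variation. Hatami, Lov\'asz and Szegedy~\cite{HLS}
call this local--global convergence, and raised the question of whether it holds
for random regular graphs.

\begin{theorem}\label{cn}
For every kernel $\ka$, the graph $G(n,\ka)$ converges in probability to a
non-random limit in the coloured neighbourhood metric. So does the uniformly
random $d$-regular graph, for each fixed $d$.
\end{theorem}

We can also count colourings.

\begin{theorem}\label{free}
For every kernel $\ka$ and every symmetric positive function $\psi$ on $[k]^2$,
\[
 \frac1n\log\sum_{\sigma\in[k]^n}\ \prod_{uv\in E(G(n,\ka))}\psi(\sigma_u,\sigma_v)
\]
converges in probability to a constant.
\end{theorem}

Earlier results of this kind rest largely on the interpolation method of Guerra
and Toninelli~\cite{GT}. With it, Bayati, Gamarnik and Tetali~\cite{BGT} proved
convergence of the independence ratio and the maximum cut; see also
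Gamarnik~\cite{Gam}, Salez~\cite{Salez} and Huang~\cite{Huang}. The method needs a
convexity property of the interaction, which fails for the minimum bisection; see
the recent discussion in~\cite{Gam26}. Convexity has lately been dispensed with for
dense Gaussian models, by Chen, Ho and Issa~\cite{CHI} and Boursier and
Mourrat~\cite{BM}, among others. Their arguments use log-concavity of the Gaussian
disorder, and ours takes a different route.

We show that any colouring that a random graph typically has can be
\emph{planted}, together with a bounded amount of extra information at each end
of each edge, without noticeably changing the distribution of the graph. We then
show that such a planting may be copied to a much larger vertex set.

Several ingredients are borrowed. Planting in this spirit goes back to Achlioptas
and Coja-Oghlan~\cite{AC} and Krzakala and Zdeborov\'a~\cite{KZ}; for its use
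in finding colourings with given local statistics, compare Backhausz, Bordenave and
Szegedy~\cite{BBS}. Revealing a few hidden values to decorrelate the others is the
pinning idea of~\cite{Mont,CKPZ}. Section~\ref{sec_size} uses a form of the
adaptive interpolation of Barbier and Macris~\cite{BMac}, guided by the
Hamilton--Jacobi viewpoint of Dominguez and Mourrat~\cite{DM}. The recursion in
Section~\ref{sec_reveal} is a version of belief propagation along self-avoiding
walks, as in Weitz~\cite{Weitz}.

Throughout, whp means with probability tending to $1$, logarithms are natural, and
we ignore rounding. We pass to subsequences whenever we need a bounded quantity
to converge.

\section{Colourings and their statistics}\label{sec_stat}

It is convenient to work with one general model. Fix $c>0$ and positive integers
$q$ and $\ell$. There are $n$ \emph{cells}, each containing $\ell$ \emph{points}.
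An \emph{edge} is an ordered pair of points, and $\Ga_n$ is a list of $N=cn$
independent uniformly random edges.

A colouring $\sigma\in[q]^n$ of the cells gives the $i$th point of cell $v$ the
colour $(\sigma_v,i)$, and gives each edge the ordered pair of colours of its ends.
The \emph{statistic} $s(\sigma,\Ga)=(s^V,s^E)$ consists of the empirical
distributions of the colours of the cells and of the edges. We compare
statistics in the $\ell_1$ norm.

\begin{theorem}\label{gen}
Let $\Phi$ be a Lipschitz function of the statistic, and let
$Z(\Ga)=\sum_\sigma\exp(n\Phi(s(\sigma,\Ga)))$. Then $n^{-1}\log Z(\Ga_n)$
converges in probability to a constant.
\end{theorem}

If $Y$ is a random element of a specified finite set $\Omega$, write
$D(Y)=\log|\Omega|-H(Y)$ for its relative entropy with respect to the uniform
distribution, and $D(Y\mid Y')=\log|\Omega|-H(Y\mid Y')$. We shall use Marton's
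inequality~\cite{Marton}: if a random word of length $m$ has relative entropy $K$
with respect to a product measure, then it can be coupled with a sample from that
measure so that the expected number of differing letters is at most $\sqrt{mK/2}$.

Most of the paper is devoted to the following result.

\begin{theorem}\label{transfer}
For $n$ in an infinite set, let $(\sigma,\Ga)$ be a random colouring and a random
list of $N$ edges. Suppose that $s(\sigma,\Ga)\to s_*$ uniformly over the
outcomes, that $D(\Ga)=o(n)$, and that $D(\sigma,\Ga)\le(a+o(1))N$. Let $\beta>0$,
and let $k=k(n)$ be any positive integers. Then for infinitely many $n$ there is a
random pair $(\sigma',\Ga')$, with $kn$ cells and $kN$ edges, such that
\[
 D(\Ga')\le\beta kN,\qquad D(\sigma',\Ga')\le(a+\beta)kN,\qquad
 \E\|s(\sigma',\Ga')-s_*\|\le\beta .
\]
\end{theorem}

Before proving this, let us deduce Theorems~\ref{gen}, \ref{main}
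and~\ref{free}. Theorem~\ref{cn} is deduced in Section~\ref{sec_further}.

\begin{proof}[Proof of Theorem~\ref{gen}]
Changing an edge changes $\log Z$ by $O(1)$. By the Hoeffding--Azuma inequality it
therefore suffices to show that $f_n=n^{-1}\E\log Z(\Ga_n)$ converges. Restrict $n$
to a sequence on which $f_n\to f=\limsup f_n$.

There are only polynomially many possible statistics. Hence there is one, $s_n$,
such that with probability at least $n^{-O(1)}$ the colourings with statistic $s_n$
contribute at least $e^{fn-o(n)}$ to $Z$. We may assume that $s_n\to s_*$. Let
$\Ga$ be $\Ga_n$ conditioned on this event, and choose $\sigma$ uniformly from
these colourings. Then Theorem~\ref{transfer} applies, with
$ca=\log q-f+\Phi(s_*)$.

Choose $m=m(n)\ge n^2$ so that $f_m\to\liminf f_n$, and let $k=\lfloor m/n\rfloor$.
For the resulting pair, the variational inequality for entropy gives
\[
 \E\log Z(\Ga')\ge kn\,\E\Phi(s(\sigma',\Ga'))+H(\sigma'\mid\Ga')
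 \ge kn(f-O(\beta)),
\]
since $H(\sigma'\mid\Ga')\ge kn\log q-D(\sigma',\Ga')$. By Marton's inequality,
$f_{kn}\ge f-O(\sqrt\beta)-o(1)$. As $kn\sim m$, we have $f_m=f_{kn}+o(1)$, and
$\beta$ was arbitrary.
\end{proof}

Let $S(\Ga)$ be the set of statistics of all colourings of $\Ga$. Taking
$\Phi=-K\|\cdot-s\|$ with $K$ large shows that the distance from any given $s$ to
$S(\Ga_n)$ converges in probability to a constant. By compactness there is a
non-random compact set $S$ with
\begin{equation}\label{haus}
 \dH(S(\Ga_n),S)\to0
\end{equation}
in probability. By Hoeffding--Azuma, the probability that this distance exceeds a
given constant is exponentially small.

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{free}]
Suppose first that $[0,1]$ is divided into $r$ equal intervals, and that on the
product of the $i$th and $j$th the kernel takes a constant value $\ka_{ij}\le C$,
with $B\ka_{ij}/C$ an integer. Take $c=Cr/2$ and $\ell=rB$. Regard a cell as $r$
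vertices, one of each class, each owning $B$ points. Retain an edge from the
$\alpha$th point of a vertex of class $i$ to a vertex of class $j$ if
$\alpha\le B\ka_{ij}/C$.

By Chernoff's inequality, the graph obtained can be coupled with $G(n',\ka)$, where
$n=\lfloor n'/r\rfloor$, so that for each $\eps>0$ the two differ, after
relabelling, in more than $\eps n$ edges with exponentially small probability. A
$k$-colouring of the vertices is a $k^r$-colouring of the cells. The sizes of the
colour classes, and the numbers of retained edges between them, are linear
functions of the statistic. This gives Theorem~\ref{free} for such $\ka$.

Outside an event of exponentially small probability, every set of $\eps n$ vertices
meets $O(\eps\log(1/\eps))n$ edges. So a nearly balanced partition can be balanced
with little effect on its densities, and \eqref{haus} gives Theorem~\ref{main},
with exponentially small error probabilities.

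Any kernel $\ka$ is an $L^1$ limit of kernels $\ka'$ of this special form. The
graphs $G(n,\ka)$ and $G(n,\ka')$ can be coupled to differ in at most
$(\|\ka-\ka'\|_1+o(1))n$ edges on average. For bounded kernels the number of
differing edges is exponentially concentrated. Changing one edge changes the
quantities in both theorems by $O(1/n)$, so the results follow, using the
Borel--Cantelli lemma for the last assertion of Theorem~\ref{main}.
\end{proof}

\section{Planted pairings}\label{sec_plant}

From now on $s_*$ and a small constant $\gamma\in(0,1)$ are fixed. A \emph{model}
consists of a rational $t\in[0,1]$, a finite set of \emph{types}, of size $A\ge2$,
and, for each $n$ in an infinite set, a random variable $\omega$, the
\emph{secret}. The secret determines the following, and perhaps more:
\begin{enumerate}
\item a colouring $\sigma$, and $(1-t)N$ edges called \emph{free};
\item $N_1=tN$ left and $N_1$ right \emph{half-edges}, each having a point and a
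type, where the type determines the colour of the point;
\item a \emph{table}, specifying how many left half-edges of each type are to be
paired with right half-edges of each type.
\end{enumerate}
Given $\omega$, the half-edges are paired uniformly at random subject to the table,
forming the \emph{planted} edges. We require that the empirical colour
distributions of the cells and of the free edges (if any) tend to $s_*^V$ and
$s_*^E$, uniformly over $\omega$. Nothing else is assumed about the law of
$\omega$.

Let $\Ga$ consist of the list of free edges and the list of planted edges, each in
random order. Let $\Delta$ be $1/N$ times the expected $\ell_1$ distance between
the vector counting planted edges by colour and $N_1s_*^E$. The \emph{value} of the
model is
\[
 V=\limsup_n\bigl(\Delta+D(\Ga)/N+\gamma D(\sigma,\Ga)/N\bigr).
\]
Merging lists, or applying any random operation that preserves the uniform
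distribution and does not look at the secret, cannot increase $D(\Ga)$ or
$D(\sigma,\Ga)$.

Conditioning on a function of $\omega$ gives another model. If the function takes
$e^{o(n)}$ values, then the average of the bracket above over these values exceeds
the original bracket by only $o(1)$. As the bracket is non-negative, we may
condition on a suitable value without increasing $V$. Similarly, we may condition
on any event determined by $\omega$ that holds whp.

\subsection{Groups and views}

Let $g$ be a constant and $b=N_1/g$. Put the left half-edges in a uniformly random
order and, independently, the right ones. \emph{Group} $j$ consists of the $j$th
block of $b$ half-edges on each side. Give each group the table closest to $1/g$
times the original one among those that fit the types in that group, breaking ties
by a fixed rule. Pair each group uniformly subject to its table, independently of
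the others. Write $M_j$ for the pairing of group $j$, and $X_j$ for the list of its
types.

\begin{lemma}\label{group}
Replacing the list of planted edges by the $g$ lists just defined changes $\Delta$
by $o(1)$, and increases $D(\Ga)$ and $D(\sigma,\Ga)$ by at most $o(n)$.
\end{lemma}

\begin{proof}
On average, each group table is within $O(\sqrt n)$ of $1/g$ times the table. Given
$\omega$ and the group tables, the overall pairing is uniform subject to their sum.
It can thus be coupled with the original pairing so that on average $O(\sqrt n)$
edges differ, which alters entropies by $O(\sqrt n\log n)$. Given the overall
pairing, the division of the edges into groups is uniform subject to the group
tables. Since these are nearly equal, its entropy is within $o(n)$ of the maximum.
\end{proof}

A \emph{view} shows the points of all the half-edges, in the order above. In
addition it may show $\sigma$; a fixed rational proportion of the free edges, taken
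in random order; the pairings of certain groups; and, for certain groups, the
results of passing the types independently through a channel. Here a
\emph{channel} is a fixed rational stochastic matrix, which may depend on the group
and the side. To \emph{pin} group $j$ is to show $X_j$. Allowing all $g$, there are
countably many views.

Call a model \emph{regular} if the table divided by $N_1$ converges, uniformly over
$\omega$, and for each view $Y$ there are constants $a_n$ such that
$\log\Pr(Y)=a_n+\op(n)$. Here $\Pr(Y)$ denotes the probability of the value
observed.

\begin{lemma}\label{regular}
Any model with $t>0$ can be made regular, without increasing its value, by
conditioning on the secret and passing to a subsequence.
\end{lemma}

\begin{proof}
A view $Y$ is a word of length $O(n)$ over an alphabet of size $n^{O(1)}$. Let
$\widetilde\Pr$ be its law after each letter is replaced by a uniformly random one
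with probability $n^{-2}$. The total variation distance between the two laws is
$O(1/n)$, so $\widetilde\Pr(Y)/\Pr(Y)\in[1/2,2]$ with probability $1-O(1/n)$. Also,
changing one letter changes $\log\widetilde\Pr$ by $O(\log n)$.

Fix $\omega$ and the number of half-edges of each type in each group. Then $Y$ is a
function of boundedly many independent uniform permutations and of independent
channel noise, and a transposition changes $O(1)$ letters. So Hoeffding--Azuma
applies to $\log\widetilde\Pr(Y)$. With overwhelming probability the numbers just
fixed are within $n^{3/5}$ of their means, and any two such choices give words that
can be coupled to differ in $O(n^{3/5})$ letters. Hence, with probability
$1-O(1/n)$,
\[
 \log\Pr(Y)=\phi_Y(\omega)+O(n^{2/3})
\]
for some function $\phi_Y=O(n\log n)$.

Classify the secrets by the values, to within $n/m$, of the table entries and of
the first $m$ functions $\phi_Y$. Let $m\to\infty$ so slowly that there are at most
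$n^{1/10}$ classes. The classes of probability less than $n^{-1/5}$ have total
probability $o(1)$, so we may condition on one of the others without increasing
$V$. Under the conditioned law, whp the displayed estimate still holds, and whp the
new probability of $Y$ is within a factor $n$ of the old.
\end{proof}

\subsection{Information and labels}

Write $\iota(Y\mid\Y)=-\log\Pr(Y\mid\Y)$, and write $U\lesssim U'$ if, for every
$\beta>0$, whp $U\le U'+\beta n$. For any conditional sub-probability distribution
$R$ we have $\E[R(Y\mid\Y)/\Pr(Y\mid\Y)]\le1$, so
\begin{equation}\label{LR}
 \iota(Y\mid\Y)\lesssim-\log R(Y\mid\Y),
\end{equation}
with an exponential tail. In particular, further conditioning can only decrease
$\iota$, in the sense of $\lesssim$.

There are only polynomially many empirical distributions on a fixed alphabet.
So \eqref{LR} also shows that if $Y$ and $z$ are words of length $m\le O(n)$ over
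fixed alphabets, with $z$ determined by $\Y$, then
$\iota(Y\mid\Y)\lesssim m\hH(Y\mid z)$. Here and below, hats denote entropy and
mutual information computed from the empirical distribution.

At least $b!/A^b$ pairings fit any given table. Hence, if $\Y$ does not involve
$M_j$,
\begin{equation}\label{crude}
 \log b!-b\log A\lesssim\iota(M_j\mid\Y)\lesssim\log b!,
\end{equation}
and the same bounds hold in expectation. In a regular model, suppose that $Y'$
consists of pairings or channel outputs extending a view $Y$. Then these bounds and
the exponential tails give
\[
 \iota(Y'\mid Y)=H(Y'\mid Y)+\op(n).
\]

Some groups are \emph{open} for the data $\Y$ if $\Y$ involves them only through
the union of their half-edges. The allocation of these half-edges among the open
groups is then uniformly random, independent of everything else, and makes no
difference to conditional probabilities of types. We regard it as omitted from the
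data except when needed.

A \emph{labelling} assigns to half-edges values in a finite set that does not
depend on $n$. For a labelling $y$ of group $j$, let $(y,X,X',y')$ be the labels
and types at the left and right ends of a uniformly chosen edge of $M_j$, and put
\[
 \hH_j(y)=\hH(X\mid y)+\hH(X'\mid y').
\]
This quantity does not depend on $M_j$.

\begin{lemma}\label{labels}
Let $U$ be a set of groups open for $\Y$, and suppose that
$\iota(X_U\mid\Y)\lesssim|U|bh$, where $h$ is constant. For every $\beta>0$ there is
a labelling $y$ of the remaining open half-edges, determined by $\Y$ and the pinning
of $U$, such that whp $\hH_j(y)\le h+\beta$ for every open group $j\notin U$.
\end{lemma}

\begin{proof}
Reveal the left half-edges of $U$ and their types one at a time, and then the right
ones. At each step, predict the type of every open half-edge on the current side
by its conditional distribution, mixed with a little of the uniform distribution.
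The total logarithmic loss on the half-edges revealed is at most
$|U|b(h+\beta/2)$ whp, and each loss is bounded.

Given $\omega$ and the past, the next half-edge is uniform among those remaining,
and group $j$ is a uniformly random subset of them. By Hoeffding--Azuma, the total
loss is therefore within $\op(n)$ of the sum over the steps of the mean loss on
group $j$. On each side, average the predictions over the steps; by convexity this
does not increase the mean loss. Let $y$ be the result, rounded to a fine net. The
mean loss of any predictor that is a function of $y$ is at least $\hH(X\mid y)$.
\end{proof}

\begin{lemma}\label{batch}
Suppose that, given $\omega$, the grouping and $\Y$, the pairing $M_j$ is still
uniform subject to its table. Let $z$ be a labelling of group $j$ determined by
$\Y$, and put
\[
 \exc(z)=\hH_j(z)-\iota(X_j\mid\Y)/b.
\]
Then the empirical law of $(z,X,X',z')$ is within $\op(1)$ of a Markov chain,
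$b\exc(z)\gtrsim0$, and
\begin{equation}\label{edge}
 b\hI(z;z')\lesssim\log b!-\iota(M_j\mid\Y)\lesssim b\bigl(\hI(z;z')+\exc(z)\bigr).
\end{equation}
If $Y=(y,y')$ is obtained by passing the types in group $j$ through channels,
independently of $\Y$, then
\begin{equation}\label{stub}
 b\bigl(\hH(y\mid z)+\hH(y'\mid z')-\exc(z)\bigr)\lesssim\iota(Y\mid\Y)
 \lesssim b\bigl(\hH(y\mid z)+\hH(y'\mid z')\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The Markov property is the law of large numbers for a uniform pairing with a given
table. The bound on $\exc(z)$ and the upper bound in \eqref{stub} follow from
\eqref{LR}. So does the lower bound in \eqref{edge}, since
$b!\,e^{-b\hI(z;z')+o(n)}$ pairings have the observed joint distribution of
$(z,z')$.

For the upper bound in \eqref{edge}, Bayes's rule and \eqref{LR} give
\begin{align*}
 \iota(M_j\mid\Y)
 &=\iota(X_j\mid\Y)+\iota(M_j\mid X_j,\Y)-\iota(X_j\mid M_j,\Y)\\
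 &\gtrsim\iota(X_j\mid\Y)+\log b!-b\hI(X;X')-b\hH(X,X'\mid z,z').
\end{align*}
For a Markov chain, $\hI(X;X')+\hH(X,X'\mid z,z')=\hH_j(z)+\hI(z;z')$, as
required. The lower bound in \eqref{stub} follows in the same way, with $Y$ in
place of $M_j$, using
$\hH(y\mid X)-\hH(X\mid y,z)=\hH(y\mid z)-\hH(X\mid z)+\op(1)$ on each side.
\end{proof}

\section{Changing the number of cells}\label{sec_size}

The \emph{datum} of a cell is its colour, together with the number of half-edges of
each side and type at each of its points. Suppose that a model has no free edges,
and that its table and its multiset of cell data are non-random. Its
\emph{$k$-fold enlargement} has $kn$ cells, carrying $k$ copies of this multiset in
a uniformly random arrangement, and $k$ times the table. Here $k$ may depend on $n$
in any way.

\begin{lemma}\label{size}
Let such a model be regular, and let $\beta>0$. Write $(\sigma',\Ga')$ for its
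$k$-fold enlargement, with a suitable constant number of groups. Then, along a
subsequence,
\[
 D(\Ga')/k\le D(\Ga)+\beta N\quad\text{and}\quad
 D(\sigma',\Ga')/k\le D(\sigma,\Ga)+\beta N.
\]
\end{lemma}

\begin{proof}
Call the two models $1$ and $2$. They have the same limiting table. Model $2$ is
regular without any conditioning, by the proof of Lemma~\ref{regular}, since all its
secrets are equivalent under permutations of the cells. We prove the first
inequality; for the second, include the colouring in every view.

Let $J$ be large and $g=J^2$. For $J\le i\le g$ and $0\le j\le J$, the view
$Y_{i,j}$ pins groups $1,\dots,j$, shows channel outputs on groups $J+1,\dots,i$,
and shows the pairings of groups $i+1,\dots,g$. We choose the channels by induction
on $i$. They will be the same in both models, and nested in $j$, so that
$Y_{i,j-1}$ may be taken to be a function of $Y_{i,j}$.

Suppose that the channels for groups before $i$ have been chosen. In either model,
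let $Y^j$ be $Y_{i-1,j}$ with $M_i$ omitted, and let $h^j=\lim H(X_i\mid Y^j)/b$.
Apply Lemma~\ref{labels} to $Y^{j-1}$ with $U=\{j\}$. By the symmetry of the open
groups, we obtain for $1\le j\le J$ a labelling $z^j$ of group $i$, determined by
$Y^j$, such that whp
\[
 \exc(z^j)\le\epsilon_j:=h^{j-1}-h^j+2/J.
\]
We may include $z^{j-1}$ in $z^j$. The important point is that
\begin{equation}\label{tele}
 \textstyle\sum_j\epsilon_j\le2\log A+2.
\end{equation}

By compactness, there is a joint law for the labels and types every neighbourhood
of which contains the empirical law with probability not tending to zero. The
information terms in Lemma~\ref{batch} are asymptotically non-random. Hence this
one law satisfies \eqref{edge} and \eqref{stub} in the limit, for every $j$ and
every channel. We now compute with it. Write $z_1,z_1'$ and $z_2,z_2'$ for the left
and right labels at level $j$ in the two models, generated independently given
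$(X,X')$.

The left channel at level $j$ acts as follows. Given $X$, sample $X'$ from the
limiting table, choose $a\in\{1,2\}$ uniformly, sample $z_a'$ given $X'$, and output
$y=(a,z_a')$. Define the right channel symmetrically. These channels are nested; at
level $0$ we use the trivial channel. We replace them by nested rational
approximations, so close that the errors below are at most $1/J$.

By Lemma~\ref{batch}, passing from $Y_{i-1,j}$ to $Y_{i,j}$ in model $1$ changes
$D/b$ by
\begin{multline*}
 c_{i,j}+I(z_1;y)+I(z_1';y')-I(z_1;z_1')+O(\epsilon_j)\\
 =c_{i,j}+\tfrac12I(z_1;z_2')+\tfrac12I(z_2;z_1')+O(\epsilon_j),
\end{multline*}
where $c_{i,j}$ depends only on the channels and the limiting table. The main term
is symmetric in the two models. By \eqref{tele}, summed over $i$ and over both
models, there is thus a level $j$ at which the total changes in $D/N$ in model $1$
and in $D/(kN)$ in model $2$ differ by $O(J^{-1}\log A)$. Moreover, in each model
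$D(Y_{J,j})$ is within $O(Jb\log A)$ of the relative entropy of the grouped graph.

It remains to compare the views $Y_{g,j}$, which show no pairings. Take $k$
independent copies of this view in model $1$, on disjoint sets of cells. Interleave
the corresponding lists at random, and then permute the $kn$ cells at random.
Stirling's formula shows that after the interleaving the relative entropy is
$kD(Y_{g,j})+O(k\log n)$, and the permutation cannot increase it.

The result is the view in model $2$, except that each group receives equally many
half-edges from each copy. We can correct this by changing the group and the
channel output of an expected $O(k\sqrt n)$ half-edges. These take boundedly many
values per half-edge, so the entropy changes by $o(kn)$. Thus at the end $D/(kN)$
in model $2$ is at most $D/N+o(1)$ in model $1$. Taking $J$ large and using
Lemma~\ref{group} completes the proof.
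\end{proof}

\section{What do the planted edges reveal?}\label{sec_reveal}

We should like to turn free edges into planted ones, using their conditional
distribution given the rest of the graph. The difficulty is that this distribution
depends on the existing pairing, so we cannot simply add it to the secret. In this
section we show that it is almost determined by information that we can add.

In an \emph{exchange} on group $j$, we choose a labelling determined by the secret,
and tell each half-edge of the group the label of its partner. Add the incoming and
outgoing labels to the types, and the refined table to the secret. Given the
enlarged secret, the pairings are again independent and uniform subject to their
tables.

We call a random variable \emph{accessible} if it is determined by the secret after
a bounded number of exchanges. For this purpose the secret is first enlarged by the
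grouping, the order of the free edges, and any further randomness that is
conditionally independent of the pairings.

Throughout this section the model is regular, with $t>0$. Ignoring types of limiting
frequency zero, write its limiting table as $p(x)p'(x')w(x,x')$, where $p$ and $p'$
are the marginals. We assume that $w>0$.

Fix a small rational $\eps>0$. The first $\eps g$ groups form the \emph{pool}, and
the others are \emph{main} groups. Some rational proportion of the free edges is
designated as \emph{kept}, leaving at least $2\eps N$ others. For each multiple
$u\le\eps$ of $1/g$, the view $Y_u$, at \emph{level} $u$, shows $\sigma$, the kept
edges, the main pairings, and $uN_1$ further free edges, and pins the first $ug$
groups.

Let $\la_u$ be the conditional density, given $Y_u$, of a free edge not yet shown.
Densities and integrals are with respect to the uniform probability measure on
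edges. Put
\[
 r_u=\lim\E\int\la_u\log\la_u,\qquad h_u=\lim H(X_j\mid Y_u)/b,
\]
where $j$ is an unpinned group in the pool. By exchangeability, $r_u$ is increasing
in $u$ and $h_u$ is decreasing.

\begin{lemma}\label{access}
Let $I,\beta>0$. There is a $g$, depending only on $I$, $\beta$, $\eps$, $A$ and the
limiting table, with the following property. If $r_u\le I+1$ for all $u$, then along
a subsequence there are a level $u$ and an accessible density $\tilde\la$ with
$\E\|\la_u-\tilde\la\|_1\le\beta$.
\end{lemma}

We first choose the level. By the Hardy--Littlewood maximal inequality, there are an
integer $L$, depending only on $I$, $\eps$ and $A$, and a level
$u\in[\eps/3,2\eps/3]$, such that
\begin{equation}\label{lip}
 (r_{u+v}-r_{u-v})+(h_{u-v}-h_{u+v})\le Lv
\end{equation}
for every multiple $v\le\eps/4$ of $1/g$. Fix this $u$, and write $h=h_u$ and
$\psi=\sqrt{\la_u}$. For random functions on edges, write $\|f\|^2=\E\int f^2$.
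Below, $g$ is a large perfect square, divisible by whatever integers are needed.

Suppose that $\Y$ is a function of $Y_u$, that $U$ consists of the next $vN_1$ free
edges, and that $I(U;Y_u\mid\Y)\le\theta vN_1$. By the chain rule, at some point in
the sequence $U$ the conditional laws of the next edge, with and without the rest
of $Y_u$, have expected relative entropy at most $\theta$. By \eqref{lip}, the
former has expected relative entropy at most $Lv+o(1)$ with respect to $\la_u$.
Squared Hellinger distance is at most relative entropy. So there is a function
$\psi'$, determined by $\Y$ and $U$, with
\begin{equation}\label{hell}
 \|\psi-\psi'\|^2\le2\theta+2Lv+o(1).
\end{equation}

The next lemma deals with a small proportion of the groups. What matters is that
this proportion does not depend on the accuracy.

\begin{lemma}\label{small}
There is a $\theta_0>0$, depending only on $L$, $A$ and the limiting table, such
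that the following holds for each $\beta'>0$ if $g$ is large enough. For any set $S$
of at most $\theta_0g$ main groups, there is a $\psi_S$ with
$\|\psi-\psi_S\|\le\beta'$ that is accessible by exchanges on $S$, provided the
pairings of the other main groups are given.
\end{lemma}

Let us first show that this suffices.

\begin{proof}[Proof of Lemma~\ref{access}]
Condition on the secret, the grouping and the order of the free edges. Then $\psi$
is a function, with values in a Hilbert space, of the independent main pairings.
Let $\psi=\sum_m\psi_m$ be its Efron--Stein decomposition by degree. Let $T_\theta$
be the operator that keeps each main pairing with probability $\theta$, resamples
the others, and averages over these choices. Then the $\psi_m$ are orthogonal and
$T_\theta\psi=\sum_m\theta^m\psi_m$; see, for example,~\cite{OD}.

By \eqref{crude}, the pairings of any $2g/d$ groups carry information at most
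$(2/d)N_1\log A$ about $U$. Apply \eqref{hell}, choosing $v$ small and then $d$
large. We find that $\psi$ is arbitrarily close to a function not involving these
pairings. Resampling each pairing with probability $1/d$ therefore changes $\psi$
arbitrarily little. The squared norm of the change is
\[
 2\sum_m\bigl(1-(1-1/d)^m\bigr)\|\psi_m\|^2\ge\sum_{m>d}\|\psi_m\|^2.
\]
So for a suitable $d$, independent of $g$ once $g$ is large, we have
$\|\sum_{m>d}\psi_m\|\le\beta/20$.

Choose $\theta>0$ with $(d+1)\theta\le\theta_0/2$ and $(d+1)^{d+2}\theta\le1$.
Lagrange interpolation gives $c_1,\dots,c_{d+1}$, with $|c_i|\le\theta^{-d}$, such
that $\sum_ic_i(i\theta)^m=1$ for $0\le m\le d$. For $m>d$ this sum has absolute
value at most $1$. Hence
\[
 \Bigl\|\psi-\sum_ic_iT_{i\theta}\psi\Bigr\|\le\beta/10.
\]

Each $T_{i\theta}\psi$ can be approximated as closely as we like by an average over
boundedly many independent trials. A trial consists of a random set $S$ of kept
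pairings, together with fresh pairings of the other main groups, all of which we add
to the secret. For large $g$, we have $|S|\le\theta_0g$ with probability close to
$1$. The pairings in a trial have the same joint law with the original secret as
the true ones. So Lemma~\ref{small} approximates the outcome of each trial, to any
desired accuracy, by an accessible function.

We obtain an accessible $\tilde\psi$ with $\|\psi-\tilde\psi\|\le\beta/4$. Take
$\tilde\la$ proportional to $\tilde\psi^2$.
\end{proof}

To prove Lemma~\ref{small} we need the fact that errors at the two ends of an edge
multiply.

\begin{lemma}\label{quad}
Let $(z,X,X',z')$ be a finite Markov chain in which $(X,X')$ has law
$p(x)p'(x')w(x,x')$, with $w>0$. Let $y$ be a function of $z$, and $y'$ a function
of $z'$. Then
\[
 I(z;z'\mid y,y')\le C\bigl(H(X\mid y)-H(X\mid z)\bigr)
 \bigl(H(X'\mid y')-H(X'\mid z')\bigr),
\]
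where $C$ depends only on $w$.
\end{lemma}

\begin{proof}
Let $\alpha,\bar\alpha$ be the conditional laws of $X$ given $z$ and given $y$, and
define $\alpha',\bar\alpha'$ similarly. Let $F=K\log K$, where
$K(\alpha,\alpha')=\sum_{x,x'}\alpha(x)\alpha'(x')w(x,x')$. Taking the two sides
independent, we have $I(z;z')=\E F(\alpha,\alpha')$. Therefore
\[
 I(z;z'\mid y,y')=\E\bigl[F(\alpha,\alpha')-F(\bar\alpha,\alpha')
 -F(\alpha,\bar\alpha')+F(\bar\alpha,\bar\alpha')\bigr].
\]
As $K$ is bounded away from zero, $F$ has bounded derivatives. Since
$\E(\alpha\mid y)=\bar\alpha$, and similarly on the right, Taylor's theorem in each
variable bounds this expression by
$O(\E\|\alpha-\bar\alpha\|_1^2\;\E\|\alpha'-\bar\alpha'\|_1^2)$. Now apply Pinsker's
inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{small}]
Let $e_0\ge2\log A$ be an integer, and put $e_d=2^{-d}e_0$ and $v_d=e_d/(8L)$.
Increasing $L$, we may assume that $v_0\le\eps/20$. Fix a large $R$, and then a much
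larger $g$.

For $0\le d\le R$, let $S$ and $Q$ be disjoint sets of main groups with
$|S|\le\theta_0g$ and $|Q|\le R+1-d$. We shall construct a labelling $y(d,S,Q)$ of
the half-edges in $Q$ with the following properties.
\begin{enumerate}
\item It is computed from $Y_{u-v_d}$ with the groups of $Q$ open.
\item The pairings in $S$ are used only through exchanges, and the labels sent
across a group $j$ are computed without using $M_j$.
\item Whp $\hH_j(y(d,S,Q))\le h+e_d$ for every $j\in Q$.
\end{enumerate}
For $d=0$ a constant labelling will do.

Suppose that the labellings have been constructed for $d$, and let $|Q|\le R-d$. For
each $j\in S$, compute $y(d,S\setminus\{j\},Q\cup\{j\})$ and exchange it on group
$j$. The \emph{transcript} consists of all labels sent or received, including those
in the recursive calls. Let $\Y$ consist of the transcript and a view $Y_{u'}$,
where $u-v_d\le u'\le u$, with the pairings of $S\cup Q$ omitted. We claim that if
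$U$ is any further list of pins or free edges contained in $Y_{u+v_d}$, then
\begin{equation}\label{claim}
 \iota(U\mid\Y)-\iota(U\mid\Y,M_S)
 =\iota(M_S\mid\Y)-\iota(M_S\mid\Y,U)\lesssim C_1\theta_0N_1e_d^2,
\end{equation}
where $C_1$ depends only on $w$. The equality is just Bayes's rule.

To prove the inequality, fix $j\in S$. Let $y$ be the tuple of all labels sent from
a half-edge of group $j$, and let $Z_j$ list the tuples received. Put
$v=g^{-1/2}$. By \eqref{lip} there are levels $u_1$ and $u_2=u_1+v$ in
$[u+v_d,u+2v_d]$ with $h_{u_1}-h_{u_2}=O(Lv)$. Let $\Y_j$ be $Y_{u_2}$ with the
pairings of $Q\cup\{j\}$ omitted. It determines $y$, and by regularity and the
symmetry of open groups,
\[
 \iota(X_j\mid\Y_j)\gtrsim bh_{u_2}.
\]
With respect to $\Y_j$, property~3 and \eqref{lip} thus give $\exc(y)\le2e_d$ whp.

We also need a much more accurate labelling. Apply Lemma~\ref{labels} to $Y_{u_1}$
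with the same pairings omitted, using the $vg$ groups pinned between levels $u_1$
and $u_2$. By \eqref{crude}, omitting these pairings increases the information in
those pins by at most $(R+1)b\log A$. We obtain a labelling $z$, determined by
$\Y_j$, with $\exc(z)=O(g^{-1/2})$ whp; the implied constant may depend on $R$, $L$
and $A$. We may include $y$ in $z$.

The number $K_j$ of pairings of group $j$ consistent with the transcript satisfies
$\log K_j=\log b!-b\hH(y,y')+o(n)$. By \eqref{LR},
\[
 \iota(Z_j\mid\Y_j)\lesssim b\bigl(\hH(y'\mid z)+\hH(y\mid z')\bigr).
\]
Since $Z_j$ is determined by $M_j$ and $\Y_j$, combining this with \eqref{edge}
gives
\begin{align*}
 \log K_j-\iota(M_j\mid\Y_j,Z_j)
 &\lesssim b\bigl(\hI(z;z')+\hH(y'\mid z)+\hH(y\mid z')-\hH(y,y')+\exc(z)\bigr)\\
 &=b\bigl(\hI(z;z'\mid y,y')+\exc(z)\bigr)\\
 &\lesssim C_1be_d^2.
\end{align*}
In the last step we used Lemma~\ref{quad}, in which each factor is at most
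$\exc(y)+\op(1)$, and took $g$ large.

Now $(\Y_j,Z_j)$ determines $\Y$, $U$ and all the other pairings in $S$. So the
chain rule and \eqref{LR} give
\[
 \iota(M_S\mid\Y,U)\gtrsim\sum_{j\in S}\iota(M_j\mid\Y_j,Z_j),
 \qquad
 \iota(M_S\mid\Y)\lesssim\sum_{j\in S}\log K_j.
\]
As $|S|b\le\theta_0N_1$, this proves \eqref{claim}.

Set $\theta_0=1/(128LC_1)$, so that the bound in \eqref{claim} is
$v_dN_1e_d/16$. For the induction step take $u'=u-v_d$, and let $U$ pin the
$m=v_dg/2$ groups between levels $u-v_d$ and $u-v_{d+1}$. The data $(\Y,M_S)$ are
equivalent to $Y_{u'}$ with the pairings of $Q$ omitted. Hence, by regularity,
\eqref{crude}, \eqref{lip} and \eqref{claim},
\[
 \iota(U\mid\Y)\lesssim mb(h+e_d/8)+Rb\log A+mb\,e_d/8\le mb(h+e_d/3).
\]
Lemma~\ref{labels} now provides $y(d+1,S,Q)$, completing the induction.

Finally, apply \eqref{claim} with $d=R$, $Q=\emptyset$ and $u'=u$, letting $U$ be the
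next $v_RN_1$ free edges. The middle expression in \eqref{claim} is $O(n)$ with an
exponential upper tail, by \eqref{LR} and \eqref{crude} applied to the refined
types. We may therefore take expectations, obtaining
\[
 I(U;Y_u\mid\Y)\le v_RN_1e_R/16+o(n).
\]
By \eqref{hell} there is a $\psi_S$, determined by $\Y$ and $U$, with
$\|\psi-\psi_S\|^2\le e_R$ for large $n$. It is accessible in the required sense, and
$e_R\to0$ as $R\to\infty$.
\end{proof}

\section{Planting the remaining edges}\label{sec_step}

We now plant the free edges in boundedly many steps. The term
$\gamma D(\sigma,\Ga)$ in the value pays for any edges that carry too much
information to be planted accurately.

To \emph{refresh} an edge is to replace it by an independent uniformly random one.
We regard the new edge as planted, with types recording its colours and the fact
that it was refreshed. Refreshing free edges chosen at random, or whole groups,
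cannot increase $D(\Ga)$ or $D(\sigma,\Ga)$. It increases $\Delta$ by at most $2/N$
per edge.

\begin{lemma}\label{step}
For each rational $0<\eta<1/4$ there is a $\delta_*\in(0,\eta)$, depending only on
$\eta$ and $\gamma$, with the following property. Given a model of value $V$ with
$\delta_*\le t\le1-\eta$, there are a $\delta\in[\delta_*,\eta]$ and, along a
subsequence, a model with $t+\delta$ in place of $t$ whose value is at most
\[
 V+O(\delta\eta\log(1/\eta)).
\]
The implied constant is absolute.
\end{lemma}

\begin{proof}
Put
\[
 I=2/\gamma,\qquad \Lambda=e^{(I+2)/\eta},\qquad
 W=\log\frac{\Lambda+1}{\eta},\qquad \xi=(\eta/W)^2.
\]
Let $\delta_i=\eta^{i+1}$ and $\delta_*=\delta_{\lceil I/\xi\rceil}$.

We start by making $w$ positive. Select each planted edge with probability
$\eta\delta_*$, and permute the right ends of the selected edges uniformly at
random. Given $\omega$, the law of the new pairing is invariant under
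type-preserving permutations on either side. So, adding the new table to the
secret, we have a model, and its value is at most $V+O(\eta\delta_*)$. Whp each
normalized table entry is at least $\eta\delta_*$ times the product of its
marginals, up to $o(1)$. Condition on this, and apply Lemma~\ref{regular}. The
result is a regular model with $w>0$.

Choose a rational $\eps\le\eta\delta_*$ with $4\eps\log A\le\xi\delta_*$, and take
$g$ from Lemma~\ref{access} with $\beta=\eta/W$. We pass to the grouped pairing,
using Lemma~\ref{group}. In all cases below the pool will be refreshed, at a cost of
$O(\eta\delta_*)$.

Consider the view showing $\sigma$, the main pairings, and all but $j$ free edges.
Let $\rho(j)$ be the conditional relative entropy $D$ of the next free edge. By
exchangeability, $\rho(j)$ is decreasing in $j$.

If $\rho(\delta_*N)\ge I$ along a subsequence, we simply refresh $\delta_*N$ free
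edges. This increases $\Delta$ by at most $2\delta_*$, but reduces $D(\sigma,\Ga)$ by
at least $I\delta_*N$. As $\gamma I=2$, we are done.

Otherwise there is an $i<\lceil I/\xi\rceil$ such that, along a subsequence,
$\rho(\delta_{i+1}N)\le I$ and $\rho(\delta_{i+1}N)-\rho(\delta_iN)\le\xi$. Put
$\delta=\delta_i$, and keep all but $\delta N$ free edges. From those not kept,
choose a list $T$ of $\tau=(1-2\eta)\delta N$ edges that are shown in no $Y_u$. The
other $2\eta\delta N$ will be refreshed.

The pins have entropy at most $2\eps N\log A\le\xi\tau$. So at every level $u$,
\[
 \rho(\delta N)\le\E\int\la_u\log\la_u\le D(T\mid Y_u)/\tau
 \le\rho(\delta_{i+1}N)+\xi.
\]
In particular $r_u\le I+1$, and we may take $u$ and $\tilde\la$ from
Lemma~\ref{access}. Write $\la=\la_u$. The same display shows that, given $Y_u$, the
expected relative entropy of $T$ with respect to $\tau$ independent samples from
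$\la$ is at most $2\xi\tau$.

\medskip
Next we replace $\tilde\la$ by a step function. Let
$\la^\circ=(1-\eta)\min\{\tilde\la,\Lambda\}$ and $m=1-\int\la^\circ$. Then $m\ge\eta$,
and $\E m\le3\eta$, since $\E\int_{\la>\Lambda}\la\le(I+2)/\log\Lambda=\eta$.

For a partition $\PP$ of the points, write $\la^\circ_\PP$ for $\la^\circ$ averaged
over products of parts. We use a standard strong form of the regularity
lemma, in the manner of~\cite{AFKS}. For any function $F$, there are a bounded
constant $A'$ and partitions $\PP$ and $\PP'$, determined by $\la^\circ$ and
$\sigma$, such that $\PP$ refines the colouring of the points and has at most $A'$
parts, and
\begin{equation}\label{reg}
 \E\|\la^\circ_\PP-\la^\circ_{\PP'}\|_1\le\eta/W,\qquad
 \|\la^\circ_{\PP'}-\la^\circ\|_{\mathrm{cut}}\le\eta/F(A').
\end{equation}
To see this, repeatedly refine using the Frieze--Kannan lemma~\cite{FK}, with
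non-random bounds on the numbers of parts. The quantity
$\E\int(\la^\circ_\PP)^2$ is increasing and at most $\Lambda^2$, so within
boundedly many rounds one of its increments is at most $(\eta/W)^2$.

We choose $F$ as follows. Consider any mixture of step functions, each with at most
$A'$ parts and with values in $[\eta,\Lambda+1]$. Approximating the logarithm by a
polynomial shows that the logarithm of the mixture is uniformly within $\eta$ of a
linear combination of indicator functions of rectangles. The sum of the absolute
values of the coefficients is bounded in terms of $A'$, $\eta$ and $\Lambda$; let
$F(A')$ be such a bound.

Replace $T$ by a list $\bar T$ of $\tau$ independent samples from the density
\[
 \bar\la=\la^\circ_\PP+m,
\]
which takes values in $[\eta,\Lambda+1]$. As $\bar\la$ is accessible, the main
pairings are still uniform, subject to refined tables, given a secret that includes
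it. Use the parts of $\PP$, with their colours, as types for the new half-edges.
Given these half-edges and their table, their pairing is also uniform, and is
independent of the others. Recording in each type the group or batch of edges to
which it belongs, we obtain a model with boundedly many types. We condition on the
event, which holds whp, that the kept free edges have colour distribution
$s_*^E+o(1)$.

It remains to bound the value. The colour distribution of $\la$ is $s_*^E+\op(1)$,
since that of the free edges not shown in $Y_u$ is. The colour distribution of
$\bar\la$ differs from it by $O(\eta)$ on average. So $\Delta$ increases by
$O(\eta\delta)$.

Let $\Y$ consist of the kept edges and the main edges, with or without $\sigma$. In
either case it suffices to show that
\begin{equation}\label{goal}
 D(\bar T\mid\Y)\le D(T\mid\Y)+O(\eta\log(1/\eta))\tau.
\end{equation}
Let
\[
 \phi(e_1,\dots,e_\tau)=\log\E\Bigl(\prod_i\bar\la(e_i)\Bigm|\Y\Bigr)
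\]
be the logarithm of the conditional density of $\bar T$. Then
$\E\phi(\bar T)=D(\bar T\mid\Y)$ and $\E\phi(T)\le D(T\mid\Y)$. Changing an edge
changes $\phi$ by at most $W$. By Marton's inequality, replacing $T$ by independent
samples from $\la$ changes $\E\phi$ by at most $W\sqrt\xi\,\tau=\eta\tau$.

Now replace these samples, one at a time, by samples from $\bar\la$. As a function
of one edge, $\phi$ is a constant plus $f$, where $e^f$ is a mixture of possible
values of $\bar\la$. In particular $f\ge\log\eta$, $|f|\le W$, and $\int f\le0$ by
Jensen's inequality. Hence
\[
 \int f(\bar\la-\la)\le\int f(\la^\circ_\PP-\la^\circ)+m\log(1/\eta)
 +W\|\la-\tilde\la\|_1.
\]
By \eqref{reg} and the choice of $F$, the first term has expectation $O(\eta)$. The
other two have expectation $O(\eta\log(1/\eta))$. Summing over the $\tau$ edges
gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
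The given pair is a model with $t=0$ and value at most $\gamma a$. Refresh $\eta N$
edges, apply Lemma~\ref{step} until fewer than $\eta N$ free edges remain, and
refresh those. After at most $1/\delta_*$ steps we have a model with no free edges
and
\[
 V\le\gamma a+O(\eta\log(1/\eta)).
\]
Choosing first $\gamma$ and then $\eta$ small, we may assume that
$V\le\beta/2$ and $V/\gamma\le a+\beta/2$.

The table and the multiset of cell data together take $e^{o(n)}$ values. Indeed,
the multiset is a partition of an integer vector of fixed dimension with entries
$O(n)$. We may thus condition on both, and then apply Lemma~\ref{regular}, without
increasing $V$.

Finally, apply Lemma~\ref{size} with $\beta/3$ in place of $\beta$, and merge the
groups. The enlargement has the same statistic as the model, up to $o(1)$ in
expectation, and so has all three required properties.
\end{proof}

\section{Further metrics and questions}\label{sec_further}

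Edge statistics alone need not determine coloured neighbourhoods. In our model they
do, because each cell may be given so many points that few edges share one. The
device of writing a neighbourhood into a colour is standard; see, for example,
Szegedy~\cite{Sz}.

\begin{proof}[Proof of Theorem~\ref{cn}]
Fix $c$, a radius $h$ and a number $k$ of colours, and let $\ell$ be large. Form
$\Ga_n^\circ$ by deleting all edges that lie inside a cell or share a point with
another edge. Whp only $O(n/\ell)$ edges are deleted.

Given a $k$-colouring $\chi$ of the cells, let $\sigma_v$ be the depth-$h$ tree of
non-backtracking walks from $v$ in $\Ga_n^\circ$. We record in it the colours
$\chi$, and the points and direction of each edge. This takes boundedly many
values. By \eqref{haus}, if $n$ and $m$ are large, then with probability close to
$1$ every such $\sigma$ is matched by a colouring $\sigma'$ of an independent
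$\Ga_m$, with statistic within $\ell^{-2}$ of that of $\sigma$.

Regard $\sigma'_v$ as a claim about the neighbourhood of $v$, and let $\chi'_v$ be
the colour of its root. Call an edge \emph{consistent} if the claims at both ends
include this edge and agree, to the appropriate depth, about what lies on either
side. This depends only on the colour of the edge, and every edge of $\Ga_n^\circ$
is consistent. Hence all but $O(m/\ell)$ edges of $\Ga_m^\circ$ are consistent.
Comparing the cell statistics, these edges account for all but $O(m/\ell)$ of the
points claimed to meet an edge.

By induction on the depth, the claim at $v$ is true of $(\Ga_m^\circ,\chi')$ unless
$v$ is within distance $h$ of one of these exceptions. The law of the multigraph on
the cells does not depend on $\ell$, the sizes of its balls are tight, and few of
them contain cycles. So the distributions of coloured balls, with points recorded,
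in $(\Ga_n,\chi)$ and $(\Ga_m,\chi')$ are within a distance tending to $0$ as
$\ell\to\infty$. The same holds with $n$ and $m$ interchanged.

In the representation of $G(n,\ka)$ in Section~\ref{sec_stat} we may take $B$ as
large as we like. So for the special kernels considered there, independent samples
of different large sizes are close in probability in the coloured neighbourhood
metric. This implies convergence to a non-random limit. General kernels follow by
approximation, since the sizes of balls in $G(n,\ka)$ are tight~\cite{BJR}, so that
changing a small proportion of the edges affects a small proportion of the balls.

For regular graphs, let a cell be a vertex with $d$ stubs, each owning $B$ points.
Take $c$ to be a large integer dividing $B$. Use the first point of each edge to
divide the edges into $c$ classes, of about $n$ edges each, in the same way at every
stub. We build a matching of the stubs in $c$ rounds. In round $j$, accept each
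edge of class $j$ that joins two distinct unmatched stubs meeting no other edge of
that class.

If a proportion $x$ of the stubs is unmatched, then whp a round matches a proportion
at least $a_dx^2$, where $a_d>0$ depends only on $d$. So the proportion left at the
end tends to $0$ as $c\to\infty$. The law of the matching is invariant under all
permutations of the stubs, so it can be completed to a uniformly random perfect
matching. Whether an edge is accepted is determined within distance $c+1$,
independently of $B$. The argument above therefore applies to the configuration
model. That model is simple with probability bounded away from zero, and the
result follows.
\end{proof}

Our proofs identify none of the limits. They also give no useful rate of
convergence, since the number of types grows very rapidly from step to step.

\begin{question}
Is there a variational formula for the limit in Theorem~\ref{gen}, valid for every
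$\Phi$?
\end{question}

Finally, now that each kernel has a limit in the partition metric, one would like to
know when two limits coincide. Conjecture~5.5 of~\cite{BR} says that, for bounded
kernels, this happens only when the two random graphs can be coupled to differ in
$o(n)$ edges. Hirst~\cite{Hirst} constructed such couplings for the planted
bisection model below its detection threshold. The arguments above do not settle
this conjecture.

\end{document}
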